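\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[margin=2.8cm]{geometry}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\M}{\mathcal M}
\newcommand{\D}{\mathcal D}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\norm}[1]{\left\Vert#1\right\Vert}

\begin{document}

\title[Sharp estimates for subelliptic wave equations]
{Sharp estimates for wave equations on contact and fat sub-Riemannian manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{35L05, 35H20, 42B15, 42B35, 53C17}
\keywords{Wave equation, sub-Laplacian, contact manifold, Besov-Lipschitz spaces,
Triebel-Lizorkin spaces, spectral multipliers}

\begin{abstract}
Let $L$ be a sub-Laplacian on a compact contact manifold of dimension $n$, with an arbitrary
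smooth metric and volume. We prove that the wave equation $\partial_t^2u+Lu=0$ loses exactly
$(n-1)|1/p-1/2|$ derivatives, endpoint included, in the Sobolev, Besov-Lipschitz and certain
Triebel-Lizorkin spaces of $L$. This is the theorem of Seeger, Sogge and Stein for a class of
equations with double characteristics and no symmetry. The result holds for all fat
distributions, and globally on M\'etivier groups. We also show that the Mihlin-H\"ormander
threshold of these operators is $n/2$.
\end{abstract}
\maketitle

\section{Introduction}

A wave can focus, and so it loses regularity in every $L^p$ scale with $p\ne2$. To measure
this loss, let $L$ be a non-negative second order operator on an $n$-dimensional manifold,
and consider the Cauchy problem
\begin{equation}\label{cauchy}
\partial_t^2u+Lu=0,\qquad u(0)=f_0,\qquad \partial_tu(0)=f_1.
\end{equation}
Put
\[
\sigma(p):=(n-1)\Big|\frac1p-\frac12\Big|.
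\]
For the Euclidean Laplacian, A.~Miyachi \cite{Mi} and J.~Peral \cite{Pe} showed that
\begin{equation}\label{MP}
\norm{u(t)}_{p}\le C_t\Big(\big\|(1+L)^{\sigma/2}f_0\big\|_p
+\big\|(1+L)^{(\sigma-1)/2}f_1\big\|_p\Big),\qquad 1<p<\infty,
\end{equation}
with the optimal value $\sigma=\sigma(p)$. A.~Seeger, C.~Sogge and E.~Stein \cite{SSS}
proved the same for elliptic operators on compact manifolds. A.~Israelsson,
S.~Rodr\'iguez-L\'opez and W.~Staubach \cite{IRS} obtained local and global versions in
Besov-Lipschitz and Triebel-Lizorkin spaces, and A.~Hassell and J.~Rozendaal \cite{HR}
treated rough coefficients. All these results concern strictly hyperbolic equations.

Strict hyperbolicity is lost when $L$ is a sub-Laplacian. The equation then has double
characteristics, caustics form in arbitrarily short time, and the propagator is not a
classical Fourier integral operator. General multiplier theorems \cite{DOS} give \eqref{MP}
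for $\sigma>Q|1/p-1/2|$, where $Q>n$ is the homogeneous dimension. On a three-dimensional
contact manifold this is twice the Euclidean loss.

D.~M\"uller and E.~Stein \cite{MS2} discovered that every $\sigma>\sigma(p)$ is admissible on
the Heisenberg group. M\"uller and Seeger \cite{MSe} reached $\sigma=\sigma(p)$ on groups of
Heisenberg type. A.~Martini, M\"uller and S.~Nicolussi Golo \cite{MMN} proved that the scale
invariant form of \eqref{MP} requires $\sigma\ge\sigma(p)$ for every sub-Laplacian.

The closest earlier work is that of Martini and M\"uller \cite{MM}, who proved \eqref{MP} for
$\sigma>\sigma(p)$ on all M\'etivier groups. They leave two problems open
\cite[Section 1.1]{MM}. One is the endpoint. The other is to treat sub-Laplacians without
symmetry, such as those on general compact contact manifolds, or even small perturbations of
the Heisenberg sub-Laplacian.

Here we solve both problems. Let $L$ be any sub-Laplacian of a fat distribution on a compact
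manifold, or a homogeneous sub-Laplacian on a M\'etivier group. The fat distributions of
corank one are precisely the contact distributions, so all compact strictly pseudoconvex CR
manifolds are covered. We prove \eqref{MP} with $\sigma=\sigma(p)$. In the spaces defined by
the spectral resolution of $L$ we also prove that
\[
\sup_{|t|\le T}\norm{u(t)}_{B^s_{p,q}}\le
C_T\Big(\norm{f_0}_{B^{s+\sigma(p)}_{p,q}}+\norm{f_1}_{B^{s+\sigma(p)-1}_{p,q}}\Big)
\]
for $s\in\R$ and $1\le p,q\le\infty$. The same estimate holds in $F^s_{p,q}$ for
$1<p<\infty$ and a range of $q$ that contains the interval between $2$ and $p$
(Theorem \ref{thm:cauchy}). The loss is optimal for every such $L$. We do not treat the
quasi-Banach range.

The method also shows that the Mihlin-H\"ormander theorem for $L$ holds with any order of
H\"older smoothness greater than $n/2$ (Theorem \ref{thm:mult}). This threshold was found on
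Heisenberg groups in \cite{Heb,MS1}. It is known on M\'etivier groups (see \cite{MM}) and on
some homogeneous spaces, such as the complex spheres \cite{CKS}. To our knowledge it was open
on general compact contact manifolds.

The proof rests on one observation. Near the characteristic set, a geodesic of length one
winds an arbitrarily large number $m$ of times. But the Hamiltonian flow of the symbol of $L$
itself, as opposed to its square root, has a differential that is bounded independently of $m$.
Indeed, fatness makes the linearised flow bounded for all time, and the remainder is a
perturbation of size $1/m$ that acts for a time $m$. The Schr\"odinger group therefore carries
ordinary isotropic wave packets to wave packets of the same size. We express the wave group
as an integral of the Schr\"odinger group, and scale the frequency of each packet inversely to
the time variable, so that its path does not move. The integration in time then compresses the
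packet to a plate, as in \cite{SSS}. The plates are summable over $m$ because the corank of a
fat distribution is less than its rank.

Several tools are borrowed. The subordination to the Schr\"odinger group comes from
\cite{MSe}, and a separate treatment of very high frequencies already appears in
\cite{MSe,MM}. The packets are those of C\'ordoba and Fefferman \cite{CF}, and we propagate
them by the expansion of Hagedorn \cite{Hag} and Combescure and Robert \cite{CR}. For earlier
work on the dynamics near a symplectic characteristic set, see \cite{Mel,CHT}. The endpoint
argument adapts the exceptional sets of \cite{SSS} and the sharp function method of Pramanik,
Rogers and Seeger \cite{PRS}.

Section \ref{s:prelim} contains the definitions and the known facts that we use. Wave packets
are studied in Section \ref{s:packets}, and the kernel estimates are derived in
Section \ref{s:kernel}. Sections \ref{s:besov} and \ref{s:TL} give the boundedness of the wave
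group (Theorems \ref{thm:besov} and \ref{thm:TL}). Sharpness is proved in
Section \ref{s:sharp}, and the applications are in Section \ref{s:appl}.

\section{Definitions and preliminaries}\label{s:prelim}

We write $a\lesssim b$ if $a\le Cb$ with $C$ independent of the variable parameters, and
$a\approx b$ if $a\lesssim b\lesssim a$.

Let $\M$ be a connected $n$-dimensional manifold with a smooth positive density $\nu$. Let
$\D\subset T\M$ be a smooth subbundle of rank $r<n$, with a smooth inner product. The
\emph{sub-Laplacian} is given locally by $L=\sum_{j=1}^rX_j^*X_j$, where $X_1,\dots,X_r$ is an
orthonormal frame of $\D$ and adjoints are taken in $L^2(\nu)$. Its principal symbol is
\[
H=\sum_{j=1}^rh_j^2,\qquad h_j(x,\xi)=\xi\cdot X_j(x).
\]
We denote the Hamiltonian flow of $H$ by $\Phi_s$, and set $\kappa=n-r$ and $Q=n+\kappa$.

\begin{defn}
The distribution $\D$ is \emph{fat} if the matrix $\big(\omega([X_i,X_j])\big)_{i,j}$ is
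invertible for every non-zero covector $\omega$ that annihilates $\D$. A \emph{M\'etivier
group} is a two-step stratified group whose first layer defines a fat distribution.
\end{defn}

If $\D$ is fat, the map $\omega\mapsto(\omega([X_1,X_j]))_{j=2}^r$ is injective on the
annihilator $\D^\perp$. Hence
\begin{equation}\label{corank}
1\le\kappa\le r-1.
\end{equation}

\emph{Throughout the paper, either $\M$ is compact without boundary and $\D$ is fat, or $\M$
is a M\'etivier group with a left-invariant metric on its first layer and Haar measure.}
In both cases $L$ is essentially self-adjoint on $C_c^\infty(\M)$.

\begin{defn}
Let $\psi_0\in C_c^\infty(-2,2)$ be real, even and equal to $1$ on $[-1,1]$. Put
$\psi=\psi_0-\psi_0(2\,\cdot)$ and $\psi_j=\psi(2^{-j}\cdot)$ for $j\ge1$. The Besov-Lipschitz
and Triebel-Lizorkin norms of $L$ are
\[
\norm f_{B^s_{p,q}}=\big\|\big(2^{js}\psi_j(\sqrt L)f\big)_{j\ge0}\big\|_{\ell^q(L^p)},
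\qquad
\norm f_{F^s_{p,q}}=\big\|\big(2^{js}\psi_j(\sqrt L)f\big)_{j\ge0}\big\|_{L^p(\ell^q)}.
\]
We also put $\Psi_j=\psi_{j-1}+\psi_j+\psi_{j+1}$, with $\psi_{-1}=0$, so that
$\psi_j\Psi_j=\psi_j$.
\end{defn}

Estimates in these norms are stated a priori, for $f\in L^2$. Our upper bounds for dyadic
pieces remain valid when $\psi$ is replaced on $[0,\infty)$ by any real smooth function
supported in $[1/2,2]$.

Let $d$ be the Carnot-Carath\'eodory distance, with balls $B(y,\rho)$. The measure $\nu$ is
doubling, and
\begin{equation}\label{vol}
\nu(B(y,\rho))\lesssim\rho^Q\quad(\rho>0),\qquad \nu(B(y,\rho))\approx\rho^Q\quad(\rho\le1).
\end{equation}
The heat kernel of $L$ satisfies Gaussian and H\"older estimates \cite{JS,VSC}. These have
the following consequence \cite[Theorem 3.1]{KP}.

\begin{lem}\label{lem:KP}
There is $\alpha>0$ such that the following holds for all large $k$ and all even
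$f\in C^k(\R)$ supported in $[-8,8]$. For $\lambda>0$ and $1\le p\le\infty$ one has
$\|f(\sqrt L/\lambda)\|_{p\to p}\lesssim\norm f_{C^k}$. For $\lambda\ge1$, the kernel of
$f(\sqrt L/\lambda)$ satisfies
\[
|K(x,y)|\lesssim\norm f_{C^k}\lambda^Q(1+\lambda d(x,y))^{-k}.
\]
If $\lambda d(x,x')\le1$, then $|K(x,y)-K(x',y)|$ satisfies this bound with the additional
factor $(\lambda d(x,x'))^\alpha$.
\end{lem}

The lemma disposes of the low frequencies. If $f\in C^\infty([0,\infty))$ is supported in
$[0,2]$, write $f=f(0)\psi_0+\sum_{j\le1}(f-f(0)\psi_0)\psi(2^{-j}\cdot)$. The $j$th term
gives an operator of norm $O(2^j)$, so
\begin{equation}\label{low}
\|f(\sqrt L)\|_{p\to p}\lesssim\norm f_{C^{k+1}},\qquad 1\le p\le\infty.
\end{equation}

Fix $T\ge1$. By a \emph{rescaling} of $L$ we mean an operator $t^2L$ with $0<t\le T$, taken
with the measure $t^{-Q}\nu$ and the distance $d/t$. The facts above hold uniformly for all
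rescalings, and so does the next lemma. We write $x=(x',x'')\in\R^r\times\R^\kappa$.

\begin{lem}\label{lem:charts}
For every rescaling and every $y\in\M$ there is a chart onto $\{|x|<1\}$, with $y$ at the
origin and $\D_y=\R^r\times\{0\}$, and an orthonormal frame in this chart, such that the
following hold uniformly.
\begin{enumerate}
\item[(i)] Write $\dd\nu=\varpi\dd x$. The function $\log\varpi$, the coefficients of the
$X_j$ and the transition maps are bounded together with all their derivatives.
\item[(ii)] The $X_j$ are uniformly linearly independent, and
$|\det\omega([X_i,X_j])|\gtrsim|\omega|^r$ for $\omega\in\D^\perp$.
\end{enumerate}
\end{lem}

\begin{proof}
Replacing $L$ by $T^2L$, we may take $T=1$. For $t=1$ the claim follows from compactness or
from left-invariance. We choose the charts so small that
$X_j=a_j'\cdot\partial_{x'}+a_j''\cdot\partial_{x''}$ with the matrix $(a_j')$ uniformly
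invertible. Note that $a_j''(0)=0$.

For $t<1$, compose these charts with $\delta_t(x)=(tx',t^2x'')$. The density becomes
$\varpi\circ\delta_t$, and the frame becomes
\[
tX_j=a_j'(\delta_tx)\cdot\partial_{x'}+t^{-1}a_j''(\delta_tx)\cdot\partial_{x''}.
\]
These are uniformly smooth. A transition map $F$ becomes $\delta_t^{-1}F\delta_t$. Its only
derivative that carries a negative power of $t$ is $t^{-1}\partial_{x'}F''$. This is bounded,
because $F$ preserves $\D$, and $\D$ makes an angle $O(t)$ with $\R^r\times\{0\}$ at the
points concerned in both charts. Finally, a covector $\omega\in\D^\perp$ at $\delta_tx$ has
$|\omega'|\lesssim t|\omega''|$. Its pull-back thus has length $\approx t^2|\omega|$, while
the brackets are multiplied by $t^2$. This gives (ii).
\end{proof}

From now on a chart is always one of these. Integration along horizontal curves shows that,
in the chart at $y$ and for small $\rho$,
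\begin{equation}\label{box}
B(y,\rho)\subset\{|x'|\le C\rho,\ |x''|\le C\rho^2\}.
\end{equation}
The $X_j$ and their first brackets span the tangent space. So for a fixed cut-off $\chi$
supported in the unit ball we have the subelliptic estimate \cite{RS}
\begin{equation}\label{subell}
\norm{\chi f}_{H^N(\R^n)}\lesssim_N\|(1+L)^Nf\|_2,\qquad N=1,2,\dots.
\end{equation}
It is obtained by iterating $\norm f_{H^{1/2}}\lesssim\sum_j\norm{X_jf}_2+\norm f_2$, and its
constants depend only on the bounds in Lemma \ref{lem:charts}. Lastly, since $L$ is real and
symmetric,
\begin{equation}\label{weyl}
\varpi^{1/2}L\,\varpi^{-1/2}=H^{\rm w}(x,D)+V(x),
\end{equation}
where $H^{\rm w}$ is the Weyl quantisation of $H$ and $V$ is uniformly smooth.

In Sections \ref{s:packets} and \ref{s:kernel}, and in Propositions \ref{prop:atom} and
\ref{prop:vector}, $L$ stands for an arbitrary rescaling, and all constants are uniform.

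\section{The Hamiltonian flow and the propagation of wave packets}\label{s:packets}

\subsection{The flow}

\begin{lem}\label{lem:flow}
There are $c,C>0$ with the following property. Let $(x_0,\xi)\in T^*\M$ with $\xi\ne0$, and
put $E=H(x_0,\xi)$. If $|s|\sqrt E\le c$, then in the chart at $x_0$ the point
$(x(s),\xi(s))=\Phi_s(x_0,\xi)$ satisfies
\[
|x(s)|+\frac{|\xi(s)-\xi|}{|\xi|}\le\min\Big(\frac12,\frac{C\sqrt E}{|\xi|}\Big).
\]
Moreover, $d\Phi_s(x_0,\xi)$ is bounded by $C$ with respect to the norm $|dx|+|d\xi|/|\xi|$.
\end{lem}

\begin{proof}
By homogeneity we may assume $|\xi|=1$. Put $\varepsilon=\sqrt E$, so that
$|s|\varepsilon\le c$. Let $\varepsilon_0$ be a small constant. If
$\varepsilon\ge\varepsilon_0$, the claim follows from Gronwall's inequality once
$c/\varepsilon_0$ is small. If $\varepsilon<\varepsilon_0$, there is
$w_*=(x_0,\omega)\in\D^\perp$ with $|\omega-\xi|\lesssim\varepsilon$, and so $|\omega|\approx1$.

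Let $\vec h_j$ be the Hamilton field of $h_j$. The Hamilton field of $H$ is
$2\sum h_j\vec h_j$. It vanishes at $w_*$, and its linearisation there is
$\mathcal F=2\Gamma\circ dh$. Here $dh=(dh_1,\dots,dh_r)$ and $\Gamma a=\sum a_j\vec h_j$,
both evaluated at $w_*$. The $r\times r$ matrix $\mathcal B=2\,dh\circ\Gamma$ has entries
$2\omega([X_j,X_i])$. It is skew-symmetric, and has a bounded inverse by fatness. Since
$\mathcal F^k=2\Gamma\mathcal B^{k-1}dh$ for $k\ge1$,
\[
e^{s\mathcal F}=I+2\Gamma\mathcal B^{-1}(e^{s\mathcal B}-I)\,dh.
\]
Thus $e^{s\mathcal F}$ is bounded uniformly in $s\in\R$.

The difference $Y(s)=\Phi_s(x_0,\xi)-w_*$ satisfies $\dot Y=\mathcal FY+O(|Y|^2)$. By
Duhamel's formula,
\[
|Y(s)|\le C_1\varepsilon+C_2\Big|\int_0^s|Y(s')|^2\dd s'\Big|.
\]
If $c$ is small, a continuity argument gives $|Y(s)|\le2C_1\varepsilon$ for
$|s|\varepsilon\le c$. The linearised equation along the trajectory is then
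$\dot Z=(\mathcal F+O(\varepsilon))Z$. Duhamel's formula and Gronwall's inequality give
$|Z(s)|\lesssim e^{C\varepsilon|s|}|Z(0)|\lesssim|Z(0)|$.
\end{proof}

As $H$ is conserved, the lemma can be iterated a bounded number of times. So whenever
$|s|\sqrt E\lesssim1$, we have $|\xi(s)|\approx|\xi|$ and $d\Phi_s$ is bounded. If in addition
$\sqrt E/|\xi|$ is small, the displacement is still $O(\sqrt E/|\xi|)$.

\subsection{Wave packets}
For the rest of this section $\delta>0$ is fixed, $\mu$ is large, and
\begin{equation}\label{Lambda}
\Lambda\ge\mu^{1/2+\delta}.
\end{equation}
A number, or a function measured in $L^2$, is \emph{negligible} if it is $O(\mu^{-N})$ for
every $N$. We put $I=[1/2,8]$, and fix a real $\beta\in C_c^\infty(\R^n)$ with $\beta=1$ for
$|x|\le1$ and $\beta=0$ for $|x|\ge2$.

\begin{defn}\label{def:packet}
Let $|\xi|\lesssim\mu$. A \emph{packet centred at} $(x_0,\xi)$ is a family $(g_v)_{v\in I}$ of
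functions which, in some chart with $|x_0|\le1/2$, are supported in
$|x-x_0|\lesssim\mu^{-1/4}$ and have the form
\[
g_v(x)=e^{iv\xi\cdot(x-x_0)}A\big(v,\mu^{1/2}(x-x_0)\big),
\]
with $A$ in a bounded subset of $C^\infty(I;\mathscr S(\R^n))$. The single function $g=g_1$ is
also called a packet.
\end{defn}

The choice of chart is immaterial. A change of coordinates transforms $\xi$ as a covector and
adds $v\xi\cdot R(x-x_0)$ to the phase, where $R$ vanishes to second order at $0$. The function
$z\mapsto\xi\cdot R(\mu^{-1/2}z)$ and its derivatives have uniform polynomial bounds, so this
term can be absorbed in $A$.

Extend the coefficients in \eqref{weyl} from $|x|\le3/4$ to $\R^n$ with a cut-off. For
$w=(x_0,\omega)$ with $|\omega|\lesssim1$, and $0<\eta\le1$, set
\[
\mathcal T_wA(x)=\varpi(x)^{-1/2}e^{i\eta^{-2}\omega\cdot(x-x_0)}A\big((x-x_0)/\eta\big).
\]
The Weyl quantisation is covariant under translations and dilations, so
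\begin{equation}\label{conj}
\eta^2L\,\mathcal T_w
=\mathcal T_w\big(\eta^{-2}H(w)+\eta^{-1}dH(w)(z,D_z)+P(w,\eta)\big).
\end{equation}
Here $P(w,\eta)$ is the second order differential operator with Weyl symbol
\[
\int_0^1(1-u)\,d^2H(w+u\eta Z)(Z,Z)\dd u+\eta^2V(x_0+\eta z),\qquad Z=(z,\zeta).
\]
Taylor's formula in $\eta$ gives, for each $k\ge1$,
\begin{equation}\label{taylor}
P(w,\eta)=\sum_{l<k}\eta^lP_l(w)+\eta^kR_k(w,\eta),
\end{equation}
where $P_0(w)$ quantises the quadratic form $\frac12d^2H(w)$. The coefficients of $P$, $P_l$
and $R_k$, and all their derivatives, have uniform polynomial bounds in $z$. Hence these
operators are uniformly bounded on $\mathscr S$.

\begin{lem}\label{lem:energy}
Let $g$ be a packet centred at $(x_0,\xi)$, and put $E=H(x_0,\xi)$. If $S\subset\R$ is a Borel
set with $\operatorname{dist}(E,S)\gtrsim E+\Lambda^2$, then $\mathbf 1_S(L)g$ is negligible.
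\end{lem}

\begin{proof}
Use \eqref{conj} with $\eta=\mu^{-1/2}$ and $\omega=\xi/\mu$. Since
$|dH(w)|\lesssim\sqrt E/\mu$, we get
$\|(L-E)^Ng\|_2\lesssim_N(\sqrt{\mu E}+\mu)^N$. The spectral theorem now gives
$\|\mathbf 1_S(L)g\|_2\lesssim_N(\mu^{1/2}/\Lambda)^N\le\mu^{-\delta N}$.
\end{proof}

\begin{prop}\label{prop:prop}
Let $(g_v)$ be a packet centred at $(x_0,\xi)$, and put $E=H(x_0,\xi)$. Assume that
\[
|\xi|\approx\mu,\qquad \sqrt E\lesssim\Lambda\lesssim\mu,\qquad |s|\lesssim1/\Lambda.
\]
Then for every $N$ there is a packet $(\tilde g_v)$ centred at $\Phi_s(x_0,\xi)$ such that
\[
\big\|e^{-isL/v}g_v-e^{ivsE}\tilde g_v\big\|_2\lesssim\mu^{-N},\qquad v\in I.
\]
\end{prop}

\begin{proof}
Dividing the time interval into a bounded number of parts, we may assume $|s|\sqrt E\le c$.
We work in the chart at $x_0$.

\smallskip\noindent\textbf{Step 1 -- The equation for the profile.}
Put $\eta=(v\mu)^{-1/2}$ and $w(\tau)=\Phi_\tau(x_0,\xi/\mu)$, for $\tau$ between $0$ and
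$\mu s$. Then $e^{-isL/v}=e^{-i\tau\eta^2L}$ at $\tau=\mu s$. The point of this normalisation
is that neither the curve $w(\tau)$ nor the final time depends on $v$. Let
\[
u(\tau)=e^{i\eta^{-2}\tau H(w(0))}\mathcal T_{w(\tau)}A(\tau).
\]
Hamilton's equations, the identity $\xi\cdot\partial_\xi H=2H$ and \eqref{conj} give
\begin{equation}\label{profile}
(i\partial_\tau-\eta^2L)u
=e^{i\eta^{-2}\tau H(w(0))}\mathcal T_{w(\tau)}\big(i\partial_\tau-P(w(\tau),\eta)\big)A.
\end{equation}
Also $g_v=\mathcal T_{w(0)}A^{\rm in}$, with $A^{\rm in}$ bounded in $C^\infty(I;\mathscr S)$.

\smallskip\noindent\textbf{Step 2 -- An approximate solution.}
Let $U(\tau,\tau')$ be the unitary propagator of the quadratic operators $P_0(w(\tau))$. It
preserves $\mathscr S$, and conjugation by it transforms the vector $(z,D_z)$ by the
corresponding linear Hamiltonian flow (see \cite{CR}). That flow is the differential of $\Phi$
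along $w$, which is bounded by Lemma \ref{lem:flow}. Thus $U(\tau,\tau')$ is uniformly bounded
on $\mathscr S$. Define $A_0(\tau)=U(\tau,0)A^{\rm in}$ and
\[
A_k(\tau)=-i\sum_{l=1}^k\int_0^\tau U(\tau,\tau')P_l(w(\tau'))A_{k-l}(\tau')\dd\tau'.
\]
Put $\tau_*=1+\mu|s|\lesssim\mu/\Lambda$. The operators in this recursion do not depend on
$v$, so by induction $A_k=O(\tau_*^k)$ in $C^\infty(I;\mathscr S)$. By \eqref{Lambda},
$\eta\tau_*\lesssim\mu^{-\delta}$. Therefore $A=\sum_{k<K}\eta^kA_k$ is bounded in
$C^\infty(I;\mathscr S)$, and \eqref{taylor} gives
\[
(i\partial_\tau-P)A=-\eta^K\sum_{k<K}R_{K-k}A_k=O(\eta^K\tau_*^{K-1})\quad\text{in }\mathscr S.
\]

\smallskip\noindent\textbf{Step 3 -- The error.}
Multiply $A$ by $\beta(\mu^{-1/4}z)$. This changes the initial value and the last expression
by negligible terms, and makes $u(\tau)$ a function in $C_c^\infty(\M)$. By \eqref{profile},
Duhamel's formula and unitarity,
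\[
\|e^{-isL/v}g_v-u(\mu s)\|_2\lesssim\mu^{-\delta K}.
\]
At $\tau=\mu s$ we have $\eta^{-2}\tau H(w(0))=vsE$. It remains to take $K\ge N/\delta$.
\end{proof}

For longer times we keep only the location of the solution.

\begin{prop}\label{prop:confine}
There is $c_0\in(0,1)$ with the following property. Let $g$ be a packet centred at $(y,\xi)$,
where $|y|\le1/4$, $\mu/2\le|\xi|\le2\mu$ and $H(y,\xi)\le\Lambda^2/4$. Let $J\ge1$ be an
integer with $J\Lambda\le c_0\mu$. Then, for $|s|\le J/\Lambda$, the function $e^{-isL}g$ is
negligible outside the Euclidean ball $\{|x-y|\le CJ\Lambda/\mu\}$ of the chart.
\end{prop}

\begin{proof}
We identify functions in $L^2(\dd x)$ supported in the chart with elements of $L^2(\nu)$, by
multiplication with $\varpi^{-1/2}$. For $w=(x_0,\zeta)$ put
\[
\phi_w(x)=(2\pi)^{-n/2}\norm\beta_2^{-1}\mu^{n/4}
\beta(\mu^{1/2}(x-x_0))\,e^{i\zeta\cdot(x-x_0)}.
\]
Then $f=\int\langle f,\phi_w\rangle\phi_w\dd w$ for $f\in L^2(\R^n)$. Give phase space the
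norm $|x_0|+|\zeta|/\mu$. For $0\le k\le J$, let $S_k$ be the ball about $(y,\xi)$ of radius
$C_1(k+1)\Lambda/\mu$, with $C_1$ large. If $c_0$ is small, then $|x_0|\le1/3$ and
$\mu/4\le|\zeta|\le3\mu$ on $S_J$. The operators
\[
\Pi_kf=\int_{S_k}\langle f,\phi_w\rangle\phi_w\dd w
\]
satisfy $0\le\Pi_k\le1$ on $L^2(\nu)$. If $f$ is a packet centred at $w_1$, then
$|\langle f,\phi_w\rangle|\lesssim_N(1+\mu^{1/2}|w-w_1|)^{-N}$ in this norm. By
\eqref{Lambda}, $(1-\Pi_k)f$ is therefore negligible whenever $w_1$ has distance at least
$\Lambda/\mu$ from the complement of $S_k$. In particular $(1-\Pi_0)g$ is negligible.

Let $U=e^{-isL/J}$. Writing $U^kg=(1-\Pi_k)U^kg+\Pi_kU^kg$, we get
\[
\|(1-\Pi_{k+1})U^{k+1}g\|_2\le\|(1-\Pi_k)U^kg\|_2
+\int_{S_k}|\langle U^kg,\phi_w\rangle|\,\|(1-\Pi_{k+1})U\phi_w\|_2\dd w.
\]
If $H(w)\le\Lambda^2$, the second factor of the integrand is negligible. Indeed,
Proposition \ref{prop:prop} applies to $\mu^{-n/4}\phi_w$, and its centre moves by
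$O(\Lambda/\mu)$ by Lemma \ref{lem:flow}. If $H(w)>\Lambda^2$, the first factor is negligible.
Indeed, by Lemma \ref{lem:energy}, up to negligible errors $g$ has spectrum in
$[0,\Lambda^2/2]$ and $\phi_w$ has spectrum in $(\Lambda^2/2,\infty)$, and $U^k$ commutes
with $L$.

These bounds are uniform in $k$, and $J\le\mu$. So $(1-\Pi_J)U^Jg$ is negligible. The range of
$\Pi_J$ consists of functions supported in the stated ball.
\end{proof}

\section{The decomposition of the kernel and the kernel estimates}\label{s:kernel}

Let $\lambda$ be large. Our aim is to estimate the kernel $W\delta_y$ of
\[
W=e^{-i\sqrt L}\,\psi(\sqrt L/\lambda).
\]
By Lemma \ref{lem:KP}, $|W\delta_y(x)|\lesssim_k\lambda^Qd(x,y)^{-k}$ for all large $k$. Hence
\begin{equation}\label{tail}
\norm{W\delta_y}_{L^1(\M\setminus B(y,\lambda))}\lesssim_N\lambda^{-N}.
\end{equation}
In this section $\Omega\subset\M$ is any measurable set with $\nu(\Omega)\lesssim\lambda^Q$.
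Functions that are negligible in $L^2$ are then negligible in $L^1(\Omega)$.

The letter $m$ runs through $1,2,4,\dots$, and we always write $\mu=m\lambda$. Put
$\beta_1=\beta$ and $\beta_m=\beta(\cdot/m)-\beta(2\,\cdot/m)$ for $m\ge2$. In a chart with
$|y|\le1/4$, define
\begin{equation}\label{um}
u_m^y(x)=\frac{k_m(x-y)}{\varpi(y)},\qquad
k_m(x)=(2\pi)^{-n}\int\beta(\mu^{1/2}x)\,e^{ix\cdot\xi}\,\beta_m(\xi/\lambda)\dd\xi.
\end{equation}
This is a superposition of packets. We have $|k_m(x)|\lesssim_N\mu^n(1+\mu|x|)^{-N}$.
Replacing $\beta(\mu^{1/2}x)$ by a fixed cut-off, or by $1$, changes $k_m$ by $O(\mu^{-N})$ in
$L^2$. It follows that
\begin{equation}\label{delta}
\delta_y=\sum_mu_m^y+O_{L^2}(\lambda^{-N}),
\end{equation}
with convergence in $H^{-n}$. By the dual of \eqref{subell}, any bounded and compactly
supported function of $L$ may be applied to this series term by term.

\subsection{Large values of $m$}
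We normalise the Fourier transform on $\R$ by $F(\tau)=\int\widehat F(s)e^{-is\tau}\dd s$.

\begin{lem}\label{lem:large}
Fix $0<\varepsilon<1$, put $\Lambda=\lambda^{1+\varepsilon}$, and let $J\ge1$ be an integer.
Let $F$ be smooth and supported in $[0,16\lambda^2]$, with $|F|\lesssim1$ and
$\int_{|s|\ge J/\Lambda}|\widehat F(s)|\dd s\lesssim_N\lambda^{-N}$ for all $N$. If
$J\Lambda\le c_0\mu$, then
\[
\norm{F(L)u_m^y}_{L^1(\Omega)}\lesssim(J\Lambda)^{n/2}\,\Lambda/\mu.
\]
\end{lem}

\begin{proof}
The hypothesis forces $m\ge2$. If $\mu>\lambda^{2+\varepsilon}$, the dual of \eqref{subell}
gives
\[
\norm{F(L)u_m^y}_2\lesssim\lambda^{2N}\norm{u_m^y}_{H^{-N}}\lesssim\mu^{n/2}(\lambda^2/\mu)^N,
\]
which is negligible.

Now let $\mu\le\lambda^{2+\varepsilon}$. Then \eqref{Lambda} holds with a $\delta$ that depends
only on $\varepsilon$. Let $u'$ be the part of \eqref{um} where $H(y,\xi)\le\Lambda^2/4$. By
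Lemma \ref{lem:energy}, $F(L)(u_m^y-u')$ is negligible. The quadratic form $H(y,\cdot)$ has
$r$ eigenvalues of size one, and the others vanish. So Plancherel's theorem gives
\[
\norm{F(L)u'}_2\lesssim\norm{u'}_2\lesssim(\Lambda^r\mu^\kappa)^{1/2}.
\]
By Proposition \ref{prop:confine} and the bound $|\widehat F|\lesssim\lambda^2$, the function
$F(L)u'=\int\widehat F(s)e^{-isL}u'\dd s$ is negligible outside a set of measure
$O((J\Lambda/\mu)^n)$. The Cauchy-Schwarz inequality gives the bound
$(J\Lambda)^{n/2}(\Lambda/\mu)^{r/2}$, and $r\ge2$.
\end{proof}

\subsection{The main range}
Write $\Phi_1(y,\theta)=(\bar x,\bar\xi)$. In any chart with $|\bar x|\le1/2$, set
\begin{equation}\label{phase}
\varphi(x,y,\theta)=H(y,\theta)-\tfrac14+\bar\xi\cdot(x-\bar x).
\end{equation}
The condition $H(y,\theta)=1/4$ says that the geodesic from $y$ to $\bar x$ has length one.

\begin{lem}\label{lem:main}
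Let $m\le\lambda^{3/4}$. Up to a negligible error,
\[
Wu_m^y=\lambda^{n+1/2}\int_{\Theta_m(y)}G_{y,\theta}\dd\theta,
\]
where $|\theta|\approx m$ and $H(y,\theta)\approx1$ on $\Theta_m(y)$. For every $N$, and in
any chart with $|\bar x|\le1/2$,
\begin{equation}\label{plate}
|G_{y,\theta}(x)|\le
C_N\big(1+\mu^{1/2}|x-\bar x|+\lambda|\varphi(x,y,\theta)|\big)^{-N}+e(x),
\qquad\norm e_2\lesssim\lambda^{-N}.
\end{equation}
The first term is understood to be zero outside the chart.
\end{lem}

\begin{proof}
\textbf{Step 1 -- Subordination.}
We have $W=F(L)$, where $F(\tau)=e^{-i\sqrt\tau}\psi(\sqrt\tau/\lambda)$ for $\tau>0$ and
$F=0$ elsewhere. Then
\[
\widehat F(s)=\frac{\lambda^2}\pi\int_0^\infty e^{i\lambda(\lambda su^2-u)}\psi(u)\,u\dd u.
\]
If $\lambda s$ lies outside a fixed neighbourhood of $[1/4,1]$, integration by parts gives
\begin{equation}\label{Fhat}
|\widehat F(s)|\lesssim_N\lambda^{-N}(1+\lambda|s|)^{-N}.
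\end{equation}
For $s=1/(\lambda v)$ with $v\in I$, the phase equals $\lambda(u-v/2)^2/v-\lambda v/4$. By
stationary phase, there are functions $b_\lambda$ in a bounded subset of $C_c^\infty(1/2,8)$
such that
\begin{equation}\label{subord}
W=\lambda^{1/2}\int_Ie^{-i\lambda v/4}\,b_\lambda(v)\,e^{-iL/(\lambda v)}\dd v
+O_{L^2\to L^2}(\lambda^{-N}).
\end{equation}

\smallskip\noindent\textbf{Step 2 -- Choice of packets.}
Take $\Lambda=\lambda$. Since $\mu\le\lambda^{7/4}$, condition \eqref{Lambda} holds. Let
$\chi\in C_c^\infty(0,\infty)$ be equal to $1$ on $[1/8,8]$, and insert the factor
$\chi(H(y,\xi)/\lambda^2)$ in \eqref{um}. By Lemma \ref{lem:energy}, this changes $Wu_m^y$ by
a negligible function. For each $v\in I$, the substitution $\xi=\lambda v\theta$ writes the
modified $u_m^y$ as $\lambda^n\int g^\theta_v\dd\theta$, where
\[
g^\theta_v(x)=\frac{v^n\beta_m(v\theta)\,\chi(v^2H(y,\theta))}{(2\pi)^n\varpi(y)}\,
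e^{iv\lambda\theta\cdot(x-y)}\,\beta(\mu^{1/2}(x-y)).
\]
Let $\Theta_m(y)$ be the set of $\theta$ for which this is non-zero for some $v\in I$. For
such $\theta$, the family $(g^\theta_v)$ is a packet centred at $(y,\lambda\theta)$. By
\eqref{subord}, the asserted representation holds with
\[
G_{y,\theta}=\int_Ie^{-i\lambda v/4}\,b_\lambda(v)\,e^{-iL/(\lambda v)}g^\theta_v\dd v.
\]

\smallskip\noindent\textbf{Step 3 -- Integration in $v$.}
Apply Proposition \ref{prop:prop} with $s=1/\lambda$. By homogeneity,
$\Phi_{1/\lambda}(y,\lambda\theta)=(\bar x,\lambda\bar\xi)$ and $sE=\lambda H(y,\theta)$. Thus
\[
G_{y,\theta}(x)=\int_Ie^{i\lambda v\varphi(x,y,\theta)}\,b_\lambda(v)\,
A\big(v,\mu^{1/2}(x-\bar x)\big)\dd v+O_{L^2}(\lambda^{-N}),
\]
with $A$ bounded in $C^\infty(I;\mathscr S)$. Integration by parts in $v$ gives \eqref{plate}.
\end{proof}

\begin{prop}\label{prop:piece}
For all $m$ one has
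$\norm{Wu_m^y}_{L^1(\Omega)}\lesssim\lambda^{(n-1)/2}m^{-1/4}$.
\end{prop}

\begin{proof}
First let $m\le\lambda^{3/4}$. By Lemma \ref{lem:flow}, $|\bar\xi|\approx m$. So
$\lambda\varphi$ is an affine function of $x$ with gradient of size $\mu$, and
\[
\lambda\mu^{-1/2}|H(y,\theta)-\tfrac14|\lesssim\mu^{1/2}|x-\bar x|+\lambda|\varphi|.
\]
For large $N$, the first term in \eqref{plate} therefore has integral in $x$ at most
\[
C\mu^{-(n+1)/2}\big(1+\lambda\mu^{-1/2}|H(y,\theta)-\tfrac14|\big)^{-2}.
\]
Diagonalising $H(y,\cdot)$, we see that
\begin{equation}\label{shell}
\big|\{\theta:\ |\theta|\lesssim m,\ H(y,\theta)\lesssim1,\
|H(y,\theta)-\tfrac14|\le\gamma\}\big|\lesssim m^\kappa\gamma,\qquad\gamma>0.
\end{equation}
Integration in $\theta$ now gives
\begin{equation}\label{count}
\norm{Wu_m^y}_{L^1(\Omega)}\lesssim
\lambda^{n+1/2}\cdot\mu^{-(n+1)/2}\cdot m^\kappa\mu^{1/2}\lambda^{-1}
=\lambda^{(n-1)/2}m^{(\kappa-r)/2}.
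\end{equation}
By \eqref{corank}, the last exponent is at most $-1/2$.

Next let $m>\lambda^{3/4}$. By \eqref{Fhat}, Lemma \ref{lem:large} applies with
$\varepsilon=1/(16(n+1))$ and $J=\lceil2\lambda^\varepsilon\rceil$. It gives the bound
\[
\lambda^{n/2+(n+1)\varepsilon}m^{-1}=\lambda^{(n-1)/2}\lambda^{9/16}m^{-1}
\le\lambda^{(n-1)/2}m^{-1/4}.\qedhere
\]
\end{proof}

\section{Boundedness of the wave group on Besov-Lipschitz spaces}\label{s:besov}

\begin{thm}\label{thm:besov}
Let $1\le p,q\le\infty$ and $s\in\R$. For $|t|\le T$ and $\lambda>0$,
\begin{equation}\label{dyadic}
\big\|e^{it\sqrt L}\psi(\sqrt L/\lambda)\big\|_{p\to p}\lesssim(1+\lambda|t|)^{\sigma(p)}.
\end{equation}
Consequently $\|e^{it\sqrt L}f\|_{B^s_{p,q}}\lesssim\norm f_{B^{s+\sigma(p)}_{p,q}}$ for
$|t|\le T$. On a M\'etivier group, \eqref{dyadic} holds uniformly in $t\in\R$.
\end{thm}

\begin{proof}
If $\lambda|t|\lesssim1$, then \eqref{dyadic} follows from Lemma \ref{lem:KP}. Otherwise we
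pass to the rescaling $t^2L$, with $\lambda|t|$ in place of $\lambda$. Since $L$ commutes with
complex conjugation, it suffices to estimate $W$. By \eqref{tail}, \eqref{delta} and
Proposition \ref{prop:piece} with $\Omega=B(y,\lambda)$,
\[
\sup_y\norm{W\delta_y}_1\lesssim\lambda^{(n-1)/2}\sum_mm^{-1/4}\lesssim\lambda^{(n-1)/2}.
\]
This is the case $p=1$. The other cases follow by duality and interpolation with $p=2$.

For the Besov-Lipschitz estimate, apply \eqref{dyadic} with $\lambda=2^j$ to
$\Psi_j(\sqrt L)f$ when $j\ge1$, and use \eqref{low} when $j=0$. On a group, the dilations
conjugate $L$ to $t^2L$ for every $t\ne0$, which gives the last claim.
\end{proof}

\section{Boundedness of the wave group on Triebel-Lizorkin spaces}\label{s:TL}

To sum the dyadic pieces at the critical order, we need a gain for data that are spread over
many wavelengths.

\begin{prop}\label{prop:atom}
Let $\lambda\ge1$. Suppose that $a$ is supported in a ball $B$ of radius $\rho\ge1/\lambda$,
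and that $|a|\le1/\nu(B)$. Then
\[
\norm{Wa}_1\lesssim\lambda^{(n-1)/2}\big(\lambda\min(\rho,1)\big)^{-1/(16n)}.
\]
\end{prop}

\begin{proof}
\textbf{Step 1 -- Reductions.}
We may assume that $\lambda$ is large. It suffices to prove that
\begin{equation}\label{atom}
\norm{Wa}_1\lesssim\lambda^{(n-1)/2}R^{-1/(8n)}
\qquad\text{when } R:=\lambda\rho\le\lambda^{1/2}.
\end{equation}
Indeed, a larger ball can be covered by balls $B_i$ of radius $\lambda^{-1/2}$ with
$\sum\nu(B_i)\lesssim\nu(B)$, and $a$ splits accordingly.

Let $y_0$ be the centre of $B$, and take $\Omega=B(y_0,2\lambda)$. For all $y\in B$ we define
$u_m^y$ in the chart at $y_0$. By \eqref{tail} and \eqref{delta}, we have to estimate
$\sum_m\norm{Wa_m}_{L^1(\Omega)}$, where
\[
a_m=\int a(y)u_m^y\dd\nu(y)=k_m*a.
\]
By Proposition \ref{prop:piece}, the sum over $m>R^{1/(2n)}$ satisfies \eqref{atom}. From now
on $m\le R^{1/(2n)}$. In particular $m\le\lambda^{3/4}$ and $m\rho\le1$.

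We have $\norm{a_m}_1\lesssim1$. By \eqref{vol} and \eqref{box},
$\norm{a_m}_\infty\lesssim\rho^{-Q}(\mu\rho^2)^\kappa=\rho^{-r}\mu^\kappa$. Hence
\begin{equation}\label{atomL2}
\norm{Wa_m}_2\lesssim\rho^{-r/2}\mu^{\kappa/2}.
\end{equation}

\smallskip\noindent\textbf{Step 2 -- The exceptional set.}
Let $\theta_k$ run through the points of the lattice $\rho^{1/2}\mathbb Z^n$ that lie within
distance $\sqrt{n\rho}$ of $\bigcup_{y\in B}\Theta_m(y)$. Suppose that $y\in B$,
$\theta\in\Theta_m(y)$ and $|\theta-\theta_k|\le\sqrt{n\rho}$. On the segment from
$(0,\theta_k)$ to $(y,\theta)$ the covector has size $m$. We also have $H\lesssim1$ there,
because $m\rho\le1$. So Lemma \ref{lem:flow} gives, on this segment,
\begin{equation}\label{dflow}
|d\bar x|+|d\bar\xi|/m\lesssim|dy|+|d\theta|/m.
\end{equation}
We express $(\bar x,\bar\xi)$ and $\varphi$ in the chart at $\bar x(0,\theta_k)$. Then
$|\bar x|\lesssim\rho^{1/2}$ on the segment.

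The Lie derivative of the form $\xi\cdot dx$ along the Hamilton field of $H$ is $2dH-dH=dH$.
Hence $\bar\xi\cdot d\bar x=\theta\cdot dy+dH$. For fixed $x$, it follows from \eqref{phase}
that
\[
d\varphi=(x-\bar x)\cdot d\bar\xi-\theta\cdot dy.
\]
Together with \eqref{dflow}, this shows that
$|\varphi(x,y,\theta)-\varphi(x,0,\theta_k)|\lesssim m\rho$ for $|x|\lesssim\rho^{1/2}$.
Consequently, for a suitable $C$,
\begin{equation}\label{incl}
\{|x-\bar x(y,\theta)|\le\rho^{1/2},\ |\varphi(x,y,\theta)|\le\rho\}\subset
E_k:=\{|x|\le C\rho^{1/2},\ |\varphi(x,0,\theta_k)|\le Cm\rho\}.
\end{equation}
Since $|\bar\xi|\approx m$, we have $\nu(E_k)\lesssim\rho^{(n+1)/2}$. The set $E_k$ is empty
unless $|H(0,\theta_k)-1/4|\lesssim m\rho^{1/2}$. By \eqref{shell}, this holds for
$O(m^{\kappa+1}\rho^{(1-n)/2})$ values of $k$. Thus $B^*=\bigcup_kE_k$ satisfies
$\nu(B^*)\lesssim m^{\kappa+1}\rho$.

\smallskip\noindent\textbf{Step 3 -- Conclusion.}
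By the Cauchy-Schwarz inequality, \eqref{atomL2} and \eqref{corank},
\[
\norm{Wa_m}_{L^1(B^*)}\lesssim m^{\kappa+1/2}R^{-(r-1)/2}\lambda^{(n-1)/2}
\le m^{n/2}R^{-1/2}\lambda^{(n-1)/2}.
\]
The sum over $m\le R^{1/(2n)}$ is $O(R^{-1/4}\lambda^{(n-1)/2})$.

Outside $B^*$, the inclusion \eqref{incl} shows that the bracket in \eqref{plate} is at least
$R^{1/2}$. Increasing $N$ by $2$ and repeating the proof of \eqref{count}, we obtain
\[
\norm{Wu_m^y}_{L^1(\Omega\setminus B^*)}\lesssim R^{-1}m^{-1/2}\lambda^{(n-1)/2},
\qquad y\in B.
\]
Integration against $|a(y)|$ and summation in $m$ complete the proof of \eqref{atom}.
\end{proof}

The next argument follows \cite{PRS}.

\begin{prop}\label{prop:vector}
Let $1\le b<2$. For $j\ge0$, put $\lambda_j=b2^j$ and
$S_j=\lambda_j^{-\sigma(p)}e^{\pm i\sqrt L}\psi(\sqrt L/\lambda_j)$. Then
\begin{align}
\Big\|\sum_j|S_jf_j|\Big\|_p&\lesssim\Big(\sum_j\norm{f_j}_p^p\Big)^{1/p},
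&&2<p<\infty,\label{vec1}\\
\Big(\sum_j\norm{S_jf_j}_p^p\Big)^{1/p}&\lesssim\Big\|\sup_j|f_j|\Big\|_p,
&&1<p<2.\label{vec2}
\end{align}
\end{prop}

\begin{proof}
By duality it suffices to prove \eqref{vec1}, and we may assume that the sum is finite. For
$0\le k\le j$ let
\[
\mathcal A_{j,k}f(x)=\sup_{\rho\ge2^{k-j}}\frac1{\nu(B(x,\rho))}\int_{B(x,\rho)}|S_jf|\dd\nu.
\]
This operator has norm $O(\lambda_j^{-\sigma(p)})$ on $L^2$, by the maximal theorem. It has
norm $O(\lambda_j^{(n-1)/2-\sigma(p)}2^{-k/(16n)})$ on $L^\infty$, by
Proposition \ref{prop:atom} and duality. The Marcinkiewicz theorem gives
\begin{equation}\label{Ajk}
\norm{\mathcal A_{j,k}f}_p\lesssim2^{-k(1-2/p)/(16n)}\norm f_p.
\end{equation}

Put $G=\sum_j|S_jf_j|$. We estimate the mean oscillation of $G$ on $B(x,\rho)$, where
$2^{-l}\le\rho<2^{1-l}$. If $l\le0$, it is at most $2\sum_j\mathcal A_{j,j}f_j(x)$. Suppose
that $l>0$. A term with $j\ge l$ contributes at most $2\mathcal A_{j,j-l}f_j(x)$. For $j<l$,
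write $S_j=\psi_0(2^{-j-2}\sqrt L)S_j$. By Lemma \ref{lem:KP}, the oscillation of this term is
$O(2^{\alpha(j-l)}\mathbf M(S_jf_j)(x))$, where $\mathbf M$ is the Hardy-Littlewood maximal
operator. So the sharp maximal function of $G$ satisfies
\[
G^\#\lesssim\sum_j\mathcal A_{j,j}f_j+\sum_{k\ge0}\sup_{j\ge k}\mathcal A_{j,k}f_j
+\sup_j\mathbf M(S_jf_j).
\]
Bound the suprema by $\ell^p$ norms, and use \eqref{Ajk} and \eqref{dyadic}. This shows that
the right-hand side has $L^p$ norm $O((\sum\norm{f_j}_p^p)^{1/p})$.

The Fefferman-Stein inequality on spaces of homogeneous type (see \cite{PS}) states that
$\norm G_p\lesssim\|G^\#\|_p+\norm{G_\M}_p$ for $G\in L^p$. Here $G_\M$ is the mean of $G$ if
$\M$ is compact, and is zero otherwise. This inequality is unchanged by rescaling. Since
$G_\M\le\sum_j\mathcal A_{j,j}f_j$ at every point, \eqref{vec1} follows.
\end{proof}

\begin{thm}\label{thm:TL}
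The following estimates hold for $s\in\R$, uniformly in $|t|\le T$.
\begin{enumerate}
\item[(i)] If $2<p<\infty$, then
$\|e^{it\sqrt L}f\|_{F^s_{p,1}}\lesssim\norm f_{F^{s+\sigma(p)}_{p,p}}$.
\item[(ii)] If $1<p<2$, then
$\|e^{it\sqrt L}f\|_{F^s_{p,p}}\lesssim\norm f_{F^{s+\sigma(p)}_{p,\infty}}$.
\item[(iii)] If $1<p<\infty$, then
$\|(1+t^2L)^{-\sigma(p)/2}e^{it\sqrt L}f\|_p\lesssim\norm f_p$.
\end{enumerate}
On a M\'etivier group, \emph{(iii)} holds uniformly in $t\in\R$.
\end{thm}

\begin{proof}
For (i) and (ii), consider first the indices $j\ge1$ with $2^j|t|\ge1$. After a shift of the
index, Proposition \ref{prop:vector} applies to the rescaling $t^2L$, the frequencies $2^j|t|$
and the functions $2^{js}(2^j|t|)^{\sigma(p)}\Psi_j(\sqrt L)f$. It gives the required bound
for these indices. For the other indices, the operators $e^{it\sqrt L}\psi_j(\sqrt L)$ are
uniformly bounded on $L^p$. Since $\sigma(p)>0$, they contribute at most
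\[
C\sum_j2^{js}\|\Psi_j(\sqrt L)f\|_p\lesssim\norm f_{B^{s+\sigma(p)}_{p,\infty}}
\le\norm f_{F^{s+\sigma(p)}_{p,\infty}}.
\]

For (iii) we may assume, by duality and rescaling, that $p>2$ and $t=\pm1$. The low
frequencies are covered by \eqref{low}. The rest equals $\sum_{j\ge1}S_jf_j$, with $b=1$ and
\[
f_j=2^{j\sigma(p)}(1+L)^{-\sigma(p)/2}\Psi_j(\sqrt L)f.
\]
The map $f\mapsto(f_j)$ is bounded from $L^2$ to $\ell^2(L^2)$ by the spectral theorem, and
from $L^\infty$ to $\ell^\infty(L^\infty)$ by Lemma \ref{lem:KP}. So it is bounded from $L^p$
to $\ell^p(L^p)$, and \eqref{vec1} applies. The last claim follows by dilation.
\end{proof}

\section{Sharpness of the results}\label{s:sharp}

The exponent in the scale invariant estimate \eqref{dyadic} is optimal by \cite{MMN}. Our
kernel bounds show that it is attained already at one fixed time.

\begin{prop}\label{prop:sharp}
There are arbitrarily small $t>0$ such that
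$\|e^{-it\sqrt L}\psi(\sqrt L/\lambda)\|_{p\to p}\gtrsim_t\lambda^{\sigma(p)}$ for all large
$\lambda$ and all $1\le p\le\infty$.
\end{prop}

\begin{proof}
For a fat distribution, every length minimiser is the projection of a trajectory of $H$
\cite[Section 5.6]{Mo}. So for fixed $y$ and any $t_0>0$, the image of
$\{2\sqrt{H(y,\theta)}<t_0\}$ under $\theta\mapsto\bar x(y,\theta)$ contains $B(y,t_0)$. By
Sard's theorem, this map has a regular point with $t:=2\sqrt{H(y,\theta)}\in(0,t_0)$. After
passing to $t^2L$, we have a regular point $\theta_0$ with $H(y,\theta_0)=1/4$.

Define $f$ as $u_1^y$ in \eqref{um}, with $\beta_1$ replaced by a non-zero bump function
supported very close to $2\theta_0$. Then $\norm f_p\lesssim\lambda^{n-n/p}$. Since
$H(y,2\theta_0)=1$ and $\psi(1)=1$, Lemma \ref{lem:energy} gives
$\norm{Wf}_2\gtrsim\norm f_2\gtrsim\lambda^{n/2}$.

Lemma \ref{lem:main} holds for $f$ with the same proof, and $\theta$ now lies in a thin cone
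about $\theta_0$. By \eqref{plate}, the values of $\theta$ with $H(y,\theta)$ bounded away from
$1/4$ make a negligible contribution. The others lie in a neighbourhood of $\theta_0$ on which
$\theta\mapsto\bar x$ is a diffeomorphism. Hence, up to a negligible function,
\[
|Wf(x)|\lesssim\lambda^{n+1/2}\int(1+\lambda^{1/2}|x-\bar x|)^{-N}\dd\bar x
\lesssim\lambda^{(n+1)/2}.
\]
So at least half of $\norm{Wf}_2^2$ comes from a set where $|Wf|\lesssim\lambda^{(n+1)/2}$.
For $1\le p\le2$ this gives $\norm{Wf}_p^p\gtrsim\lambda^{n-(2-p)(n+1)/2}$, and therefore
$\norm{Wf}_p\gtrsim\lambda^{\sigma(p)}\norm f_p$. The case $p>2$ follows by duality.
\end{proof}

For functions with spectrum in $\sqrt L\approx\lambda$, all the norms of smoothness $s$ in this
paper are comparable to $\lambda^s\norm\cdot_p$. Thus $\sigma(p)$ cannot be replaced by a
smaller number in any of Theorems \ref{thm:besov}, \ref{thm:TL} and \ref{thm:cauchy}.

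\section{Applications to the Cauchy problem and to spectral multipliers}\label{s:appl}

\begin{thm}\label{thm:cauchy}
Let $u$ be the solution of \eqref{cauchy}, and let $s\in\R$. Then
\[
\sup_{|t|\le T}\norm{u(t)}_{X^s}\le
C_T\big(\norm{f_0}_{X^{s+\sigma(p)}}+\norm{f_1}_{X^{s+\sigma(p)-1}}\big)
\]
in each of the following cases:
\begin{enumerate}
\item[(i)] $X^s=B^s_{p,q}$, with $1\le p,q\le\infty$;
\item[(ii)] $X^s=F^s_{p,q}$, with $2<p<\infty$ and $1\le q\le p$, or $1<p<2$ and
$p\le q\le\infty$, or $p=q=2$;
\item[(iii)] $X^s=(1+L)^{-s/2}L^p$, with $1<p<\infty$.
\end{enumerate}
\end{thm}

\begin{proof}
We have $u(t)=\cos(t\sqrt L)f_0+L^{-1/2}\sin(t\sqrt L)f_1$. In cases (i) and (ii), the first
term is covered by Theorems \ref{thm:besov} and \ref{thm:TL} and the nesting of the $\ell^q$
spaces. For the second term, use the same proofs with $\psi(\tau)/\tau$ in place of
$\psi(\tau)$, and \eqref{low} for $j=0$.

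In case (iii) we may take $s=0$ and, by duality, $p\ge2$. We have
$\norm{u(t)}_p\le\norm{u(t)}_{F^0_{p,1}}$. The interpolation at the end of the proof of
Theorem \ref{thm:TL} gives $\norm f_{F^\gamma_{p,p}}\lesssim\|(1+L)^{\gamma/2}f\|_p$ for every
real $\gamma$. For $p>2$, it remains to apply Theorem \ref{thm:TL}(i) and its version for the
second term. The case $p=2$ is the spectral theorem.
\end{proof}

On a compact manifold, a multiplier theorem requires control for times that grow with the
frequency. This is provided by Lemma \ref{lem:large}. We write $C^s$ for the H\"older space of
order $s$.

\begin{thm}\label{thm:mult}
Let $s>n/2$. Let $F$ be a bounded Borel function on $[0,\infty)$ such that
\[
\sup_{\lambda>0}\norm{F(\lambda\,\cdot)\psi}_{C^s(0,\infty)}<\infty.
\]
Then $F(\sqrt L)$ is of weak type $(1,1)$, and is bounded on $L^p$ for $1<p<\infty$.
\end{thm}

The number $n/2$ cannot be lowered, since an $L^p$ estimate of this kind requires
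$s\ge n|1/p-1/2|$ \cite[Theorem 1.1]{MMN}.

\begin{proof}
\textbf{Step 1 -- Smooth pieces.}
Let $R\ge1$, and let $g$ be supported in $[1/4,4]$, with $\norm g_{C^k}\lesssim_kR^k$ for all
$k\ge0$. We claim that, for $0<\varepsilon<1$,
\begin{equation}\label{smoothmult}
\sup_{\lambda>0}\|g(\sqrt L/\lambda)\|_{1\to1}\lesssim_\varepsilon R^{n/2+3n\varepsilon}.
\end{equation}
If $\M$ is a group or $R\le\lambda$, we pass to $t^2L$ with $t=R/\lambda$, and so reduce to
the case $R=\lambda$. If $\M$ is compact and $R>\lambda$, we do not rescale. In that case
Lemma \ref{lem:KP} gives
\[
\|g(\sqrt L/\lambda)\|_{1\to1}\lesssim\|g(\sqrt L/\lambda)\|_{1\to2}\lesssim(1+\lambda)^{Q/2}.
\]
As $Q\le2n$, this suffices when $\lambda$ is bounded or $R\ge\lambda^2$. In both cases we may
therefore assume that $\lambda$ is large and $\lambda\le R\le\lambda^2$. Also in both cases,
the ball $\Omega=B(y,\lambda^{\varepsilon-1}R)$ has measure $O(\lambda^{Q\varepsilon})$.

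By Lemma \ref{lem:KP}, the $L^1$ norm of $g(\sqrt L/\lambda)\delta_y$ outside $\Omega$ is
$O(\lambda^{-N})$. Inside $\Omega$ we use \eqref{delta}. The $k$th derivative of
$\tau\mapsto g(\sqrt\tau/\lambda)$ is $O((R/\lambda^2)^k)$. So this function satisfies the
hypotheses of Lemma \ref{lem:large} with $J=\lceil\lambda^{2\varepsilon-1}R\rceil$. The terms
with $c_0\mu\ge J\Lambda$ thus contribute $O((J\Lambda)^{n/2})$ in total. For the other terms,
the Cauchy-Schwarz inequality and $\norm{u_m^y}_2\lesssim\mu^{n/2}$ give a total of
$O(\lambda^{Q\varepsilon/2}(J\Lambda)^{n/2})$. Since $J\Lambda\lesssim\lambda^{3\varepsilon}R$,
this proves \eqref{smoothmult}.

\smallskip\noindent\textbf{Step 2 -- H\"ormander's condition.}
Let $K_j$ be the kernel of $F(\sqrt L)\psi(2^{-j}\sqrt L)$. On a group, $j$ runs through
$\mathbb Z$, and the kernel bounds of Lemma \ref{lem:KP} hold for all $\lambda>0$ by dilation.
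On a compact manifold we need only $j\ge0$, as the remaining operator has finite rank and a
smooth kernel.

Use a compactly supported mollifier with enough vanishing moments to write
$F(2^j\cdot)\psi=\sum_{l\ge0}2^{-ls}g_{j,l}$, where $g_{j,l}$ is as in Step 1 with $R=2^l$.
Take $\varepsilon$ small. By \eqref{smoothmult} and Lemma \ref{lem:KP}, there are positive
constants $c$, $c'$ and $k$ such that, for $\rho\ge0$,
\[
\int_{d(x,y)\ge\rho}|K_j(x,y)|\dd\nu(x)
\lesssim\sum_{l\ge0}\min\big(2^{-cl},2^{kl}(1+2^j\rho)^{-1}\big)\lesssim(1+2^j\rho)^{-c'}.
\]
The operator with kernel $K_j$ is unchanged by composition with $\psi_0(2^{-j-1}\sqrt L)$. So
the case $\rho=0$ and the H\"older bound of Lemma \ref{lem:KP} give
\[
\int|K_j(x,y)-K_j(x,y')|\dd\nu(x)\lesssim(2^jd(y,y'))^\alpha.
\]
Summation in $j$ yields
\[
\sup_{y,y'}\sum_j\int_{d(x,y)\ge2d(y,y')}|K_j(x,y)-K_j(x,y')|\dd\nu(x)<\infty.
\]
This is H\"ormander's integral condition. Since $F(\sqrt L)$ is bounded on $L^2$, the
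Calder\'on-Zygmund theorem on spaces of homogeneous type \cite{CW} shows that it is of weak
type $(1,1)$. Interpolation and duality give the $L^p$ bounds.
\end{proof}

\begin{thebibliography}{99}

\bibitem{CW} R.~Coifman and G.~Weiss, \emph{Analyse harmonique non-commutative sur certains
espaces homog\`enes}, Lecture Notes in Math. 242, Springer, 1971.

\bibitem{CHT} Y.~Colin de Verd\`iere, L.~Hillairet and E.~Tr\'elat, Spectral asymptotics for
sub-Riemannian Laplacians, I, \emph{Duke Math. J.} 167 (2018).

\bibitem{CR} M.~Combescure and D.~Robert, Semiclassical spreading of quantum wave packets and
applications near unstable fixed points of the classical flow, \emph{Asymptot. Anal.} 14
(1997).

\bibitem{CF} A.~C\'ordoba and C.~Fefferman, Wave packets and Fourier integral operators,
\emph{Comm. Partial Differential Equations} 3 (1978).

\bibitem{CKS} M.~Cowling, O.~Klima and A.~Sikora, Spectral multipliers for the Kohn
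sublaplacian on the sphere in $\mathbb C^n$, \emph{Trans. Amer. Math. Soc.} 363 (2011).

\bibitem{DOS} X.~T.~Duong, E.~M.~Ouhabaz and A.~Sikora, Plancherel-type estimates and sharp
spectral multipliers, \emph{J. Funct. Anal.} 196 (2002).

\bibitem{Hag} G.~Hagedorn, Semiclassical quantum mechanics III, \emph{Ann. Physics} 135
(1981).

\bibitem{HR} A.~Hassell and J.~Rozendaal, $L^p$ and $\mathcal H^p_{FIO}$ regularity for wave
equations with rough coefficients, arXiv:2010.13761.

\bibitem{Heb} W.~Hebisch, Multiplier theorem on generalized Heisenberg groups,
\emph{Colloq. Math.} 65 (1993).

\bibitem{IRS} A.~Israelsson, S.~Rodr\'iguez-L\'opez and W.~Staubach, Local and global
estimates for hyperbolic equations in Besov-Lipschitz and Triebel-Lizorkin spaces,
arXiv:1802.05932.

\bibitem{JS} D.~Jerison and A.~S\'anchez-Calle, Estimates for the heat kernel for a sum of
squares of vector fields, \emph{Indiana Univ. Math. J.} 35 (1986).

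\bibitem{KP} G.~Kerkyacharian and P.~Petrushev, Heat kernel based decomposition of spaces of
distributions in the framework of Dirichlet spaces, \emph{Trans. Amer. Math. Soc.} 367 (2015).

\bibitem{MM} A.~Martini and D.~M\"uller, An FIO-based approach to $L^p$-bounds for the wave
equation on 2-step Carnot groups: the case of M\'etivier groups, arXiv:2406.04315.

\bibitem{MMN} A.~Martini, D.~M\"uller and S.~Nicolussi Golo, Spectral multipliers and wave
equation for sub-Laplacians: lower regularity bounds of Euclidean type,
\emph{J. Eur. Math. Soc.} 25 (2023).

\bibitem{Mel} R.~Melrose, The wave equation for a hypoelliptic operator with symplectic
characteristics of codimension two, \emph{J. Analyse Math.} 44 (1984/85).

\bibitem{Mi} A.~Miyachi, On some estimates for the wave equation in $L^p$ and $H^p$,
\emph{J. Fac. Sci. Univ. Tokyo Sect. IA Math.} 27 (1980).

\bibitem{Mo} R.~Montgomery, \emph{A tour of subriemannian geometries, their geodesics and
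applications}, Amer. Math. Soc., 2002.

\bibitem{MSe} D.~M\"uller and A.~Seeger, Sharp $L^p$ bounds for the wave equation on groups of
Heisenberg type, \emph{Anal. PDE} 8 (2015).

\bibitem{MS1} D.~M\"uller and E.~M.~Stein, On spectral multipliers for Heisenberg and related
groups, \emph{J. Math. Pures Appl.} 73 (1994).

\bibitem{MS2} D.~M\"uller and E.~M.~Stein, $L^p$-estimates for the wave equation on the
Heisenberg group, \emph{Rev. Mat. Iberoamericana} 15 (1999).

\bibitem{Pe} J.~Peral, $L^p$ estimates for the wave equation, \emph{J. Funct. Anal.} 36
(1980).

\bibitem{PS} G.~Pradolini and O.~Salinas, Commutators of singular integrals on spaces of
homogeneous type, \emph{Czechoslovak Math. J.} 57 (2007).

\bibitem{PRS} M.~Pramanik, K.~Rogers and A.~Seeger, A Calder\'on-Zygmund estimate with
applications to generalized Radon transforms and Fourier integral operators,
\emph{Studia Math.} 202 (2011).

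\bibitem{RS} L.~Rothschild and E.~M.~Stein, Hypoelliptic differential operators and nilpotent
groups, \emph{Acta Math.} 137 (1976).

\bibitem{SSS} A.~Seeger, C.~Sogge and E.~M.~Stein, Regularity properties of Fourier integral
operators, \emph{Ann. of Math.} 134 (1991).

\bibitem{VSC} N.~Varopoulos, L.~Saloff-Coste and T.~Coulhon, \emph{Analysis and geometry on
groups}, Cambridge University Press, 1992.

\end{thebibliography}
\end{document}
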